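# Link homotopy of essential links in aspherical 3-manifolds

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** We classify links with non-contractible components in aspherical 3-manifolds up to link homotopy, for any number of components. Milnor's link group with its peripheral structure turns out to be a complete invariant. If no two components have conjugate non-trivial powers, the classes have integer coordinates whose only indeterminacy comes from singular tori. These coordinates are of finite type, and they determine the Vassiliev filtration over the integers. For word-hyperbolic fundamental groups the classification is algorithmic.

## INTRODUCTION

Two links in a 3-manifold $M$ are *link homotopic* if one can be deformed into the other while distinct components stay disjoint. Milnor [Mi] introduced this relation, together with a group and peripheral elements designed to classify it. In $S^3$ he settled the case of three components, and Levine [Le] that of four. Milnor's data are no longer sufficient for four components ([Hu], see also [A-M]). Habegger and Lin [H-L] obtained the classification in $S^3$ by a different route, as an orbit space of string links.

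For other 3-manifolds, Kaiser [K] studied quotients of the free module on the set $\mathfrak H(M)$ of link homotopy classes. He presented the homotopy skein modules in terms of loops and singular tori, guided by the idea that relations in skein modules are the obstructions to finite type invariants (compare [Li-1]). Two problems lie behind that work.

**Problem 1:** Determine the set $\mathfrak H(M)$ itself.

**Problem 2:** Determine its finite type invariants, and decide whether they separate it.

Several families of invariants are known. Equivariant and affine linking numbers were studied by Schneiderman [Sc] and by Chernov and Rudyak [C-R]. Koschorke [Ko] defined higher invariants from configuration spaces. Stees [St-1, St-2] extended Milnor's concordance invariants to closed 3-manifolds; each of his invariants is defined when the preceding ones vanish, and lies in an orbit space. We know of no classification for an arbitrary number of components in a 3-manifold with infinite fundamental group.

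We solve Problem 1 in every compact oriented aspherical 3-manifold, for links with at most one contractible component. We determine the finite type invariants when the components are non-contractible and have no conjugate non-trivial powers. The answers are simpler than in $S^3$. The lifts of the components to the universal cover form a string link with infinitely many strands, and Poincaré duality makes the group of this string link rigid. Links with two or more contractible components are not classified here.

The induction on components is Milnor's, and the use of geometric automorphisms to describe indeterminacy is Levine's. The application of Stallings' theorem follows [H-L]. The lower central series over $\pi_1(M)$ is also the basic tool of [St-1, St-2]. The main new steps are the rigidity result 4.1 and its version for families, 6.2.

## 1. STATEMENT OF THE MAIN RESULTS

Throughout, $M$ is a compact connected oriented aspherical 3-manifold. Fix a basepoint $*$, in $\partial M$ if the boundary is not empty. Put $B=\partial M$ in that case, and $B=\{*\}$ if $M$ is closed. The group $\pi=\pi_1(M,*)$ is torsion-free. Links $L=(K_1,\dots,K_n)$ are ordered, oriented and disjoint from $B$. A knot is *essential* if it is not null-homotopic, and a link is essential if all its components are.

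Let $\Pi(L)$ be the groupoid of homotopy classes of paths in $M\setminus L$ with ends in $B$, modulo the relations that any two meridians of the same component, based at the same point, commute. Its group $G(L)$ at $*$ is *Milnor's link group*. A path from $*$ to $K_i$ determines a meridian $m\in G(L)$ and a longitude $\lambda\in G(L\setminus K_i)$. We call $(m,\lambda)$ a *peripheral pair* of $K_i$.

An *equivalence* $\theta:\Pi(L)\to\Pi(L^*)$ is an isomorphism such that

1. $\theta$ commutes with the projections to $\Pi(\emptyset)$;
2. $\theta$ fixes the classes of paths in $B$;
3. $\theta$ carries the peripheral pairs of $K_i$ to those of $K_i^*$, for each $i$.

For closed $M$ this is an isomorphism of link groups over $\pi$ that preserves the peripheral structure. In that case a conjugation by an element of $\ker(G(L)\to\pi)$ is called *inner*. If $\partial M\ne\emptyset$, only the identity is called inner.

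**Theorem 1.1.** *Suppose that at most one component of $L$ is null-homotopic. Then $L^*$ is link homotopic to $L$ if and only if there is an equivalence $\Pi(L)\to\Pi(L^*)$. If $L$ is essential, every equivalence is induced by a link homotopy, up to an inner one.*

Next we give normal forms. For an essential link let $\Lambda_i$ be the set of components of the preimage of $K_i$ in the universal cover $\tilde M$. Its elements are the *lines of colour $i$*. Put $\Lambda=\bigsqcup\Lambda_i$.

Fix a tuple $\gamma=(\gamma_1,\dots,\gamma_n)$ of non-trivial elements of $\pi$. Let $\mathfrak H_\gamma$ be the set of link homotopy classes of links with $K_i$ freely homotopic to $\gamma_i$. A *marking* of such a link is a choice, for each $i$, of a line of colour $i$ whose stabilizer has positive generator $\gamma_i$. It identifies $\Lambda_i$ with $\pi/\langle\gamma_i\rangle$. Link homotopies transport markings. If $\mathfrak M_\gamma$ denotes the set of marked classes, then
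$$\mathfrak H_\gamma=\mathfrak M_\gamma/Z_\gamma,\qquad Z_\gamma=\prod_i Z(\gamma_i)/\langle\gamma_i\rangle .$$
Here the centralizer $Z(\gamma_i)$ acts by changing the marking. It is the fundamental group of the free loop space at $\gamma_i$ [K, 6.1]. Thus $Z_\gamma$ consists of singular tori modulo rotations of the components. If $\pi$ is word-hyperbolic then $Z_\gamma$ is finite, and it is trivial if in addition no $\gamma_i$ is a proper power.

Call $\gamma$ *independent* if, for $i\neq j$, no non-trivial power of $\gamma_i$ is conjugate to a power of $\gamma_j$. A *tree of degree* $d\ge1$ is the $\pi$-orbit of a tuple $(\ell_0,\dots,\ell_d)$ of lines of distinct colours, in which $\ell_0$ has the largest colour and $\ell_1$ the smallest. Let $T$ be the set of all trees.

**Tree Construction.** Fix a marked link $L_0$. For $t=(\ell_0,\dots,\ell_d)$, join a point of $\tilde M$ by arcs to these lines and project to $M$. In general position this gives an embedded star. A regular neighbourhood $D_t\cong D^2\times I$ of it meets $L_0$ in a trivial braid with strands $0,\dots,d$. We call $D_t$ a *tree ball*. Choose these balls one after another so that they are disjoint.

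Let $\beta_t$ be the pure braid in which strands $1,\dots,d$ are vertical and strand $0$ follows the commutator $[\dots[z_1,z_2],\dots,z_d]$ of their meridians. For $d=1$ it follows $z_1$. For a finitely supported function $\mu:T\to\mathbb Z$, let $L_\mu$ be the marked link obtained by inserting $\beta_t^{\mu_t}$ in each $D_t$.

**Theorem 1.2.** *If $\gamma$ is independent, then $\mu\mapsto L_\mu$ is a bijection from the free abelian group on $T$ to $\mathfrak M_\gamma$.*

The coordinates $\mu_t$ are thus integer valued analogues of Milnor's invariants. They are defined without vanishing assumptions, they satisfy no relations, and they are complete. For example, let $M$ be closed and hyperbolic, and let the $\gamma_i$ represent primitive closed geodesics with distinct images. Then no marking is needed, and the $\mu_t$ are coordinates on $\mathfrak H_\gamma$.

Let $V_k\subset\mathbb Z\mathfrak M_\gamma$ be spanned by the alternating sums of the resolutions of singular links with $k$ double points between distinct components. An invariant has *order at most $k$* if it vanishes on $V_{k+1}$. By 1.2, the map $L_\mu\mapsto\prod t^{\mu_t}$ identifies $\mathbb Z\mathfrak M_\gamma$ with $\mathbb Z[t^{\pm1}:t\in T]$.

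**Theorem 1.3.** *Let $\gamma$ be independent.*

a) *$V_k$ is the ideal generated by the products $\prod(t-1)^{\nu_t}$ with $\sum\nu_t\deg t\ge k$. Hence $V_k/V_{k+1}$ is free abelian on the monomials in trees of total degree $k$, and $\mu_t$ has order $\deg t$.*

b) *Integer valued finite type invariants separate $\mathfrak M_\gamma$. If $Z_\gamma$ is finite, they also separate $\mathfrak H_\gamma$.*

In $S^3$, by contrast, the real valued finite type link homotopy invariants of links with at most five components are polynomials in the linking numbers [M-T]. Theorem 1.3 is closer to the results for string links in [BN, Li-2].

The last theorem needs no independence assumption. It applies to closed hyperbolic manifolds, handlebodies, and thickened surfaces of genus at least two.

**Theorem 1.4.** *If $\pi$ is word-hyperbolic, there is an algorithm that decides whether two essential links in $M$ are link homotopic.*

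Section 2 recalls two lemmas of Milnor in the form we need. Section 3 computes the kernel of $G(L)\to\pi$. Section 4 proves the rigidity result and Theorem 1.1. Sections 5, 6 and 7 prove the other three theorems.

## 2. LINK GROUPS AND LINK HOMOTOPIES

Write $L'=L\setminus K_n$. Let $N=N(L)$ be the kernel of $G(L)\to\pi$, and let $N_i$ be the subgroup generated by the meridians of $K_i$. It is abelian and normal, and $G(L)/N_i=G(L\setminus K_i)$. We use the same letters for the corresponding subgroups at the other points of $B$. An equivalence $\theta$ induces an equivalence $\theta'$ between the sublinks obtained by deleting the last component.

By general position, a link homotopy is a sequence of ambient isotopies fixing $B$ and of crossing changes of a component with itself. A link homotopy of $L'$ extends to one of $L$, because $K_n$ can be kept out of the balls in which crossings are changed.

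**Lemma 2.1 (Milnor).** *A link homotopy induces an equivalence.*

*Proof.* This is clear for isotopies. Consider a self-crossing change in a ball $D$. Take the path groupoid of $M\setminus(L\cup\operatorname{int}D)$, and make the meridians of each component commute. Let $a,b$ and $a',b'$ be the meridians at the incoming and outgoing ends in $\partial D$. For either crossing, the Wirtinger relations now reduce to $a'=a$ and $b'=b$. So the two groupoids are the same quotient. The longitude of the component involved changes only by its own meridians. $\square$

**Lemma 2.2 (Milnor).** *Let $(m,\lambda)$ and $(m^*,\lambda^*)$ be peripheral pairs of the last components of $L'\cup K$ and $L'\cup K^*$. Suppose $\lambda=\lambda^*$ in $G(L')$. Then there is a link homotopy between the two links whose equivalence satisfies $\theta'=\mathrm{id}$ and $\theta(m)=m^*$.*

*Proof.* If the based loops are homotopic in $M\setminus L'$, move the last component and its basing path by such a homotopy. When the path crosses the last component, its meridian is conjugated by an element of $N_n$, which has no effect.

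In general the loops differ by a product of commutators $[a,b]$, where $a$ and $b$ are meridians of one component of $L'$. It suffices to treat a single commutator. Join the basing paths of $a$ and $b$ to an arc, make it embedded, and let $D$ be a thin neighbourhood of it. Then $D\cap L'$ is a trivial two-string tangle, which we view as a crossing. The commutator of its two meridians is conjugate to $[a,b]^{\pm1}$.

By the Wirtinger relations there is a loop $s$ in $\partial D\setminus L'$ that represents this commutator, and that becomes trivial when the crossing is changed. (Take the quotient of the meridians at the two ends of the under-strand.) By the first paragraph we may assume that $K^*$ is $K\cdot gs^{\pm1}g^{-1}$, with both knots, their basing paths and $g$ outside $D$.

Now change the crossing in $D$, homotope $K$ to $K^*$, and change the crossing back. The two crossing changes induce inverse maps on $\Pi(L')$, and all three steps respect the meridian. $\square$

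## 3. THE KERNEL OVER THE FUNDAMENTAL GROUP

From now on $L$ is essential unless stated otherwise. A basing path determines a line $\ell$, by lifting to $\tilde M$. Two peripheral pairs belonging to the same line are conjugate under $N$. Choose a meridian $x_\ell\in N$ for each line. Let $N^j$ be the lower central series, with $N^1=N$, and put $\mathrm{gr}_j=N^j/N^{j+1}$.

Let $A$ be the graded ring of non-commutative integer polynomials in variables $X_\ell$, $\ell\in\Lambda$, modulo all monomials in which a colour is repeated. The letter $\tau$ will denote a non-empty set of lines of distinct colours. Let $\mathrm{Lie}(\tau)\subset A$ be spanned by the iterated brackets that contain each $X_\ell$, $\ell\in\tau$, exactly once.

For any $\ell_1\in\tau$, the brackets $[\dots[X_{\ell_1},X_{\ell_2}],\dots,X_{\ell_j}]$ beginning with $X_{\ell_1}$ form a basis of $\mathrm{Lie}(\tau)$. They span by the Jacobi identity, and the coordinates in this basis are the coefficients of the monomials beginning with $X_{\ell_1}$. Sorting the basis by its last letter gives, for $|\tau|\geq2$,
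$$\mathrm{Lie}(\tau)=\bigoplus_{\ell\in\tau\setminus\ell_1}[\mathrm{Lie}(\tau\setminus\ell),X_\ell].\tag{1}$$
Moreover each map $U\mapsto[U,X_\ell]$ occurring here is injective.

**Proposition 3.1.**

a) *$N$ is generated by the $x_\ell$, and $N^{n+1}=1$. The assignment $x_\ell\mapsto1+X_\ell$ embeds $N$ in the units of $A$.*

b) *Taking leading terms identifies $\mathrm{gr}_j$ with $\bigoplus_{|\tau|=j}\mathrm{Lie}(\tau)$. The group $\pi$ acts by permuting the variables.*

c) *The $x_\ell$ with $\ell\notin\Lambda_i$ generate a complement to $N_i$ in $N$.*

*Proof.* Let $\tilde E$ be the complement of the lines in $\tilde M$. Since $\pi$ is torsion-free, the lines form a locally finite family of properly embedded copies of $\mathbb R$. Since $\tilde M$ is contractible, the Thom isomorphism shows that $H_1(\tilde E)$ is free on their meridians and that $H_2(\tilde E)=0$.

Stallings' theorem [Sta] says that a homomorphism which is bijective on $H_1$ and onto on $H_2$ induces isomorphisms of all lower central quotients. It applies to the map $F\to\pi_1(\tilde E)$ from the free group on the $x_\ell$.

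The group $N$ is obtained from $\pi_1(\tilde E)$ by making the normal closure of each colour abelian. Let $R$ be obtained from $F$ in the same way. Both are products of $n$ abelian normal subgroups, so both are nilpotent of class at most $n$ by Fitting's theorem. Hence $R\cong N$.

The map $R\to A^\times$ is well defined, because the ideal generated by the variables of one colour has square zero. An iterated commutator with a repeated colour is trivial in $R$. So $\mathrm{gr}_j$ is spanned by the commutators that correspond to the bases above, and their leading terms are linearly independent. This proves a) and the description of $\mathrm{gr}_j$.

The action of $\pi$ on $\mathrm{gr}_j$ is determined by its action on $\mathrm{gr}_1$, where it permutes the meridians. Part c) follows from the presentation of $R$. $\square$

The stabilizer $\pi_\tau$ of $\tau$ fixes each of its lines, since their colours differ. So $\pi_\tau$ is trivial or infinite cyclic, and it acts trivially on $\mathrm{Lie}(\tau)$.

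We regard a $\pi$-module $W$ as a local system on $M$. A *cocycle* on $\Pi(L)$ is a function $c$ with values in this system such that $c(pq)=c(p)+p\cdot c(q)$, and $c=0$ on paths in $B$. These cocycles are the elements of $H^1(M\setminus L,B;W)$.

**Lemma 3.2.** *Let $W$ be a direct sum of modules induced from trivial modules over trivial or infinite cyclic subgroups. Then every cocycle on $\Pi(\emptyset)$ with values in $W$ is zero if $\partial M\ne\emptyset$, and is a coboundary if $M$ is closed.*

*Proof.* Poincaré duality gives $H^1(M,\partial M;W)\cong H_2(M;W)$. By asphericity and Shapiro's lemma, this is a sum of second homology groups of trivial or infinite cyclic groups. So it vanishes. $\square$

## 4. RIGIDITY AND PROOF OF THEOREM 1.1

**Proposition 4.1.** *Let $\theta$ be a self-equivalence of an essential link. If $\theta'=\mathrm{id}$ and $\theta$ fixes a meridian of $K_n$, then $\theta$ is inner.*

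*Proof.* Put $P^j=N^j\cap N_n$. Suppose that $\theta(p)p^{-1}\in P^j$ for all $p\in\Pi(L)$. This holds for $j=1$. We will arrange it for $j+1$, after composing $\theta$ with an inner equivalence that preserves the hypotheses. Since $P^{n+1}=1$, this proves the proposition.

By 3.1, the module $W=P^j/P^{j+1}$ is the sum of the $\mathrm{Lie}(\tau)$ for which $|\tau|=j$ and $\tau$ contains a line of colour $n$. The classes $c(p)$ of $\theta(p)p^{-1}$ form a cocycle with values in $W$. Its restriction to $N$ is a $\pi$-equivariant homomorphism. Therefore $a(\ell)=c(x_\ell)$ defines an equivariant map $a:\Lambda\to W$. It vanishes on $\Lambda_n$ by hypothesis. We show in two steps that $a=0$.

*Step 1: the form of $a(\ell)$.* Let $\ell$ have colour $i<n$. The meridian $\theta(x_\ell)$ is congruent to $x_\ell$ modulo $N_n$, so it belongs to the same line. Thus $\theta(x_\ell)=ux_\ell u^{-1}$ with $u\in N$. Since $N_i$ centralizes $x_\ell$, we may take $u$ in the complement given by 3.1 c).

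If $u\ne1$ has leading term $U$, then $[u,x_\ell]$ has the non-zero leading term $[U,X_\ell]$. So $U$ has degree at least $j-1$. It follows that the component $a(\ell)_\tau$ is zero unless $\ell\in\tau$, and that
$$a(\ell)_\tau\in[\mathrm{Lie}(\tau\setminus\ell),X_\ell].\tag{2}$$
For $j=1$ this already gives $a=0$.

*Step 2: a relation among the $a(\ell)$.* The cocycle $c$ defines a class in $H^1(M\setminus L,\partial M;W)$. Its coboundary in
$$H^2(M,M\setminus L;W)\cong H_1(L;W)$$
is the twisted cycle whose lift to $\tilde M$ is $\sum_\ell a(\ell)\,\ell$. By the exact sequence of the triple, this cycle is zero in $H^2(M,\partial M;W)\cong H_1(M;W)$.

Fix $\tau$. Suppose first that $\pi_\tau$ is trivial. The element $a(\ell)$ has finite support and is fixed by the infinite stabilizer of $\ell$. So $a(\ell)_\tau=0$.

Now suppose that $\pi_\tau$ is infinite cyclic. The orbit of $\tau$ contributes to $H_1(M;W)$ the summand
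$$H_1(\tilde M/\pi_\tau;\mathrm{Lie}(\tau))\cong\mathrm{Lie}(\tau).$$
The component of our cycle in it is $\sum_{\ell\in\tau}a(\ell)_\tau\,[\ell/\pi_\tau]$. Each circle $\ell/\pi_\tau$ generates $H_1(\tilde M/\pi_\tau)$. Hence
$$\sum_{\ell\in\tau}\pm\,a(\ell)_\tau=0 .$$
The term of colour $n$ is zero. Apply (1), taking for $\ell_1$ the line of colour $n$. By (2), the remaining terms lie in different summands, so they all vanish.

Thus $c$ vanishes on $N$ and descends to $\Pi(\emptyset)$. If $\partial M\neq\emptyset$, then $c=0$ by 3.2. If $M$ is closed, then $c$ is a coboundary, and we remove it by composing $\theta$ with conjugation by an element of $P^j$. This conjugation is the identity on $N_n$ and on $G(L')$, so the hypotheses persist. $\square$

*Proof of Theorem 1.1.* Necessity is 2.1. For the converse, number the components so that $L'$ is essential, and use induction on $n$. The case $n=0$ is trivial.

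Let $\theta:\Pi(L)\to\Pi(L^*)$ be an equivalence. By induction, $\theta'$ is induced by a link homotopy up to an inner equivalence. Both of these extend over the last component. So we may assume that the two links have the same sublink $L'$, and that $\theta'=\mathrm{id}$.

If $(m,\lambda)$ is a peripheral pair of $K_n$, then $(\theta(m),\lambda)$ is one of $K_n^*$. By 2.2 there is a link homotopy from $L$ to $L^*$ whose equivalence $\psi$ satisfies $\psi'=\mathrm{id}$ and $\psi(m)=\theta(m)$. If $K_n$ is essential as well, then $\psi^{-1}\theta$ is inner by 4.1. $\square$

## 5. PROOF OF THEOREM 1.2

In this section and the next, $\gamma$ is independent. An equivalence of marked links is *marked* if it induces the identity on $\Lambda$.

Stabilizers of lines of different colours now intersect trivially. So $\langle\gamma_n\rangle$ acts freely on the sets $\tau$ of lines of $L'$. In each $\mathrm{Lie}(\tau)$ take the basis that begins with the smallest colour. These bases are permuted freely, and their orbits correspond to the trees of top colour $n$. We obtain:

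$(\ast)$ *$\mathrm{gr}_dN(L')$ is a free $\mathbb Z[\gamma_n^{\pm1}]$-module, with one generator $e_t$ for each tree $t$ of degree $d$ and top colour $n$. In particular $1-\gamma_n$ is injective on it, and its cokernel is free abelian on the $e_t$.*

Let $\lambda\in G(L')$ lie over $\gamma_n$. If $u\in N(L')$ has leading term $U\ne0$, then
$$u\lambda u^{-1}\lambda^{-1}\ \text{ has leading term }\ (1-\gamma_n)U\neq0.\tag{3}$$

**Lemma 5.1.** *Every marked self-equivalence is inner.*

*Proof.* By induction on $n$ we may assume $\theta'=\mathrm{id}$. Let $(m,\lambda)$ be a peripheral pair of the marked line of colour $n$. Its image is $u(m,\lambda)u^{-1}$ for some $u\in N$. The image of $u$ in $N(L')$ commutes with $\lambda$, so it is trivial by (3). Thus $u\in N_n$ and $\theta(m)=m$. Now apply 4.1. $\square$

We prove 1.2 by induction on $n$. Let $\mu'$ be the restriction of $\mu$ to the trees of top colour less than $n$. Deleting strand $0$ makes $\beta_t$ vertical. So the sublink $L'$ of $L_\mu$ is the normal form with coordinates $\mu'$.

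Fix $\mu'$. Base the last component by a path belonging to its marking; we may assume that the tree balls were chosen to miss this path. Let $\lambda(\mu)\in G(L')$ be its longitude.

Let $t$ have top colour $n$ and degree $d$. Increasing $\mu_t$ by $k$ multiplies $\lambda(\mu)$ on the left by a conjugate of the $k$-th power of the commutator defining $\beta_t$. This factor lies in $N(L')^d$. Its class in $\mathrm{gr}_d$ is $\pm k\gamma_n^se_t$, where the sign and $s$ depend only on $D_t$. Renormalize $e_t$ so that this class is $ke_t$.

*Surjectivity.* Take a marked link. By induction we may assume that its first $n-1$ components are in normal form, with coordinates $\mu'$. Let $\lambda$ be a longitude belonging to the marked line of colour $n$.

Suppose we have found $u\in N(L')$ and an extension $\mu$ of $\mu'$ with
$$u\lambda u^{-1}\equiv\lambda(\mu)\pmod{N(L')^d}.$$
For $d=1$ any choice works. By $(\ast)$, the class of $u\lambda u^{-1}\lambda(\mu)^{-1}$ in $\mathrm{gr}_d$ has the form
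$$\sum_t k_te_t+(1-\gamma_n)U.\tag{4}$$
Add $k_t$ to $\mu_t$, and multiply $u$ on the left by an element of class $-U$. The congruence then holds modulo $N(L')^{d+1}$. After finitely many steps it is an equality, and 2.2 gives a marked link homotopy to $L_\mu$.

*Injectivity.* Suppose that $L_\mu$ and $L_\nu$ are marked link homotopic. By induction $\mu'=\nu'$. By 5.1 the induced self-equivalence of $L'$ is inner. Therefore $\lambda(\nu)$ is conjugate to $\lambda(\mu)$ under $N(L')$.

Suppose $\mu\ne\nu$, and let $d$ be the lowest degree in which they differ. Then $\lambda(\nu)\lambda(\mu)^{-1}$ has leading term $\sum_{\deg t=d}(\nu_t-\mu_t)e_t$. By (3) this lies in the image of $1-\gamma_n$, which contradicts $(\ast)$. $\square$

**Remark.** Independence cannot be omitted. For three parallel cores of a solid torus, $\gamma_3$ acts trivially on the lines. Conjugating the longitude by one meridian then changes the triple coordinate by a linking number, as it does in $S^3$.

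## 6. POLYNOMIAL FAMILIES AND PROOF OF THEOREM 1.3

Let $\mathcal F$ be the ring of integer valued functions on a cube $\{0,1\}^k$. Let $\mathcal F_r$ consist of those given by polynomials of degree at most $r$, with $\mathcal F_r=0$ for $r<0$. The square-free monomials of degree at most $r$ form a basis of $\mathcal F_r$.

Take any marked link $L$ and finitely many disjoint tree balls $D$ for it. For each ball choose $f_D\in\mathcal F_d$, where $d$ is the degree of its tree. Insert the $f_D(\varepsilon)$-th power of the corresponding braid in $D$. We call the resulting links $L_\varepsilon$, $\varepsilon\in\{0,1\}^k$, a *polynomial family*. The resolutions of a singular link with $k$ mixed double points form such a family, with balls of degree one. Our aim is to show that $\mu_t(L_\varepsilon)$ belongs to $\mathcal F_{\deg t}$.

Let $\Gamma$ be the path groupoid, with ends in $B$, of the complement of $L$ and the open balls. It has natural surjections $\varphi_\varepsilon:\Gamma\to\Pi(L_\varepsilon)$. Let $\Gamma^1$ be the kernel of the map from its group at $*$ to $\pi$, and let $\Gamma^j$ be the lower central series of $\Gamma^1$.

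The lifted balls cut the lines into arcs. Choose a meridian $y_a\in\Gamma^1$ for each arc $a$. These normally generate $\Gamma^1$, so they generate it modulo $\Gamma^{n+1}$. Use one $y_a$ on each line $\ell$ as $x_\ell$ in 3.1.

A *section* of $N$ is a family $u_\varepsilon\in N(L_\varepsilon)$. By 3.1 it is an element of $A\otimes\mathcal F$. Let $A_m$ be the part of $A$ of degree $m$, and put
$$A^{(r)}=\bigoplus_m A_m\otimes\mathcal F_{m-r},\qquad\text{so that}\quad A^{(r)}A^{(s)}\subset A^{(r+s)}.$$
A section is *polynomial* if it lies in $A^{(0)}$. It is *polynomial below degree $j$* if its components of degree less than $j$ do. The multiplication rule has two consequences.

**(P1)** If $y\in1+A^{(r)}$ with $r\geq1$, and $f\in\mathcal F_r$, then $y^f=\sum_i\binom fi(y-1)^i$ lies in $A^{(0)}$. The same holds after truncating at any degree.

**(P2)** Let $g\in\pi$, and let the sections $u_\ell$ be polynomial below degree $j$. Then $u_\ell X_{g\ell}u_\ell^{-1}$ lies in $A^{(1)}$ below degree $j+1$. So the substitution $X_\ell\mapsto u_\ell X_{g\ell}u_\ell^{-1}$ takes $A^{(0)}$ to elements that are polynomial below degree $j+1$.

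**Lemma 6.1.** *For each arc $a\subset\ell$ we have $\varphi(y_a)=u_ax_\ell u_a^{-1}$ with $u_a$ polynomial. For $w\in\Gamma^r$ and $f\in\mathcal F_r$, the section $\varphi(w)^f$ is polynomial.*

*Proof.* Consider a ball of degree $d$, with braid $\beta$, and let $F$ be the free group on its $d+1$ bottom meridians. The braid $\beta$ lies in the $d$-th lower central subgroup of the pure braid group. So the longitude $w$ of any strand of $\beta$ lies in $F^d$, and that of the same strand of $\beta^f$ is $w^f$ modulo $F^{d+1}$.

If the strand has colour $i$, the image of $F$ in $N/N_i$ is generated by $d$ meridians and has class at most $d$. Thus the longitude equals $w^f$ modulo $N_i$. For the arcs $a,a'$ at the two ends of a lifted strand we conclude that
$$\varphi(y_{a'})=v\,\varphi(y_a)\,v^{-1},\qquad v=\varphi(g)\,\varphi(w)^{\pm f_D}\varphi(g'),\tag{5}$$
with fixed $g,g'\in\Gamma^1$ and $w\in\Gamma^d$.

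Suppose that all $u_a$ can be chosen polynomial below degree $j$. This is trivial for $j=1$. Below degree $j+1$ we then have $\varphi(y_a)-1\in A^{(1)}$, and hence $\varphi(w)-1\in A^{(r)}$ for all $w\in\Gamma^r$. By (P1), $\varphi(w)^f$ is polynomial below degree $j+1$ for $f\in\mathcal F_r$. In particular this holds for each $v$ in (5).

Every arc of $\ell$ is reached from the arc of $x_\ell$ by crossing finitely many balls. So all $u_a$ can be chosen polynomial below degree $j+1$. Induction on $j$ proves both assertions. $\square$

By 6.1 and (P2), conjugation by $\varphi(g)$ preserves the polynomial sections of $N$. We may therefore define polynomial sections at every point of $B$ by transport along $\Gamma$. The sections $u\,\varphi(p)$, with $u$ polynomial and $p\in\Gamma$, form a groupoid. We call them the *polynomial sections of $\Pi$*. The same terminology applies modulo $N_i$, by setting the variables of colour $i$ equal to zero.

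Each longitude is a product of fixed paths and of the factors $\varphi(w)^{f_D}$ found above. So longitudes are polynomial sections.

Let $s$ be a section that is polynomial below degree $j$. Remove its leading terms successively, using powers of commutators in the $x_\ell$, which are polynomial by (P1). This writes $s=vs_0$, with $s_0$ polynomial and $v$ a section of $N^j$. The class of $v$ defines the *defect*
$$\delta_j(s)\in\mathrm{gr}_j\otimes(\mathcal F/\mathcal F_j).$$
It is independent of the factorization. It vanishes exactly when $s$ is polynomial below degree $j+1$, and it satisfies $\delta_j(ss')=\delta_j(s)+s\cdot\delta_j(s')$.

**Lemma 6.2.** *Let $\theta_\varepsilon:\Pi(L_\varepsilon)\to\Pi(L^*_\varepsilon)$ be marked equivalences between two polynomial families. After composition with inner equivalences, they carry polynomial sections to polynomial sections.*

*Proof.* Suppose that the images of polynomial sections are polynomial below degree $j$. This is trivial for $j=1$.

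For a line $\ell$ of colour $i$, let $(x_\ell,\lambda_\ell)$ be its peripheral pair. We have
$$\theta(x_\ell,\lambda_\ell)=u_\ell\,(x_\ell^*,\lambda_\ell^*)\,u_\ell^{-1},$$
where $u_\ell$ is a section of the complement to $N_i$ in 3.1 c). Let $g$ be the image of $\lambda_\ell$ in $\pi$. If $u_\ell$ is polynomial below degree $r$, with $r<j$, then modulo $N_i$
$$0=\delta_r(\theta\lambda_\ell)=(1-g)\,\delta_r(u_\ell).$$
By independence, $\langle g\rangle$ acts freely on the sets $\tau$ without colour $i$. Hence $\delta_r(u_\ell)=0$. It follows that $u_\ell$ is polynomial below degree $j$.

On $N$, the map $\theta$ is the substitution $X_\ell\mapsto u_\ell X_\ell u_\ell^{-1}$. By (P2), it takes polynomial sections of $N$ to sections that are polynomial below degree $j+1$. So the cocycle $p\mapsto\delta_j(\theta\varphi(p))$ vanishes on $\Gamma^1$. It also vanishes on paths in $B$, and thus is a cocycle on $\Pi(\emptyset)$.

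Apply 3.2 with $W=\mathrm{gr}_j\otimes(\mathcal F/\mathcal F_j)$. Either the cocycle is zero, or $M$ is closed and the cocycle is removed by conjugating with a section of $N^j$. After this, all polynomial sections have images that are polynomial below degree $j+1$. The induction ends at $j=n+1$. $\square$

**Proposition 6.3.** *For every polynomial family, the function $\varepsilon\mapsto\mu_t(L_\varepsilon)$ belongs to $\mathcal F_{\deg t}$.*

*Proof.* Use induction on $n$. The sublinks $L'_\varepsilon$ form a polynomial family, since the braids in balls of top colour $n$ become vertical. By induction their normal forms are a polynomial family too. Choose marked link homotopies to these normal forms, and adjust the induced equivalences by 6.2. The longitude of $K_n$ then becomes a polynomial section $\lambda$ of the link groups of the normal forms.

Now carry out the surjectivity argument of section 5 for all $\varepsilon$ at once. If the functions $\mu$ and the section $u$ found so far are polynomial, then so is $u\lambda u^{-1}\lambda(\mu)^{-1}$. Its class lies in $\mathrm{gr}_d\otimes\mathcal F_d$. Hence in (4) we have $k_t\in\mathcal F_d$ and $U\in\mathrm{gr}_d\otimes\mathcal F_d$. By (P1), $-U$ is the class of a polynomial section. So the corrected $\mu$ and $u$ are again polynomial. $\square$

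*Proof of Theorem 1.3.* a) Put $|\nu|=\sum\nu_t\deg t$, and let $I_k$ be the ideal in the statement. The Taylor coefficient of $\prod(t-1)^{\nu_t}$ is the linear function
$$L_\mu\longmapsto\prod_t\binom{\mu_t}{\nu_t}.$$
The ideal $I_k$ is the common kernel of these functions for $|\nu|<k$. By 6.3, each of them has degree less than $k$ on a cube of resolutions of $k$ double points. So its alternating sum over the cube is zero. This proves $V_k\subset I_k$.

For the converse we use Stanford's argument [Stan]. Let $J$ be the augmentation ideal of the pure braid group of $D_t$. Then
$$\beta_t^{\mu_t}(\beta_t-1)^{\nu_t}\in J^{\nu_t\deg t}.$$
Also $J^r$ is spanned by the resolutions of singular braids with $r$ double points. Different strands in $D_t$ have different colours, so these double points are mixed. Applying this in each ball gives $I_k\subset V_k$.

b) The $\mu_t$ separate $\mathfrak M_\gamma$ by 1.2. Now let $Z_\gamma$ be finite, and let $L$ and $L^*$ be distinct in $\mathfrak H_\gamma$. Mark $L$. For a large enough finite set $S$ of trees, the finite type invariant
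$$h=\sum_{t\in S}\bigl(\mu_t-\mu_t(L)\bigr)^2$$
vanishes at $L$ but at no marking of $L^*$. The product of the values of $h$ over all markings is a finite type invariant on $\mathfrak H_\gamma$. It distinguishes $L$ from $L^*$. $\square$

## 7. PROOF OF THEOREM 1.4

Fix $M$ with $\pi$ word-hyperbolic. Links are piecewise linear, and link homotopies are finite sequences of elementary moves. The tuple $\gamma$ need not be independent.

We use the following facts about the torsion-free hyperbolic group $\pi$. Each non-trivial element lies in a unique maximal cyclic subgroup, and this subgroup is malnormal. The conjugacy problem, root extraction and membership in cyclic subgroups are solvable [Ly]. It is decidable whether an equation $a^kb^l=c$ has a solution in integers [M-N-U].

These facts have three consequences.

1. One can decide whether the components of two links are freely homotopic, and list the finitely many markings. So it suffices to decide marked link homotopy.
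2. Only finitely many lines have finite orbit under $\gamma_n$, and they can be listed. For any other line $\ell$, and any $\ell'$, one can decide whether $\gamma_n^k\ell=\ell'$ for some $k$, and find the unique such $k$. So the kernel of $1-\gamma_n$ on $\mathrm{gr}_dN(L')$ has a computable finite basis, and one can compute in the cokernel, which is free abelian.
3. One can compute in $\Pi(L)$. The group $G(L)$ is recursively presented, so a search expresses any given element of $N$ as a word in the $x_\ell$. Its image in $A$ is then explicit. In particular, a link homotopy with prescribed effect on finitely many elements can be found by search whenever one exists.

We now prove two statements together, by induction on $n$. Marked link homotopy is decidable; and one can compute finitely many link homotopies that generate the marked self-equivalences of $L$ modulo inner ones.

By induction we may assume that the two given links have the same marked sublink $L'$. Write $N$ for $N(L')$. Let $Q$ be the group generated by the finitely many self-equivalences already computed for $L'$. The group $H=N\rtimes Q$ acts on $G(L')$ by
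$$(u,\theta')\,g=u\,\theta'(g)\,u^{-1}.$$
Let $\lambda,\lambda^*$ be longitudes belonging to the marked lines of the last components. By 2.1 and 2.2, the links are marked link homotopic if and only if $\lambda^*\in H\lambda$.

The group $H$ is nilpotent of class at most $2n$. To see this, note that $Q$ acts trivially on the quotients of the normal series $G(L')\supset N\supset\dots\supset N^n=1$. By Kaloujnine's theorem its image $\bar Q$ in $\operatorname{Aut}G(L')$ has class less than $n$. An equivalence is determined by this image and by its values on one path to each further component of $B$. So $H$ embeds in a semidirect product of finitely many copies of $N$ with $\bar Q$, and $\bar Q$ acts trivially on their lower central quotients.

Let $H_d$ be the stabilizer of $\lambda$ modulo $N^d$. It contains $N^d$. Since $H$ acts trivially on $\mathrm{gr}_d$, the map
$$\kappa:H_d\to\mathrm{gr}_d,\qquad h\mapsto h(\lambda)\lambda^{-1},$$
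is a homomorphism. Its kernel is $H_{d+1}$, and on $N^d$ it is given by $1-\gamma_n$.

Suppose we have a finite set $S$ generating $H_d$ modulo $N^d$. For $d=1$ take the generators of $Q$. Let $\bar\kappa$ be the induced map from $\langle S\rangle$ to the cokernel of $1-\gamma_n$. Its kernel is generated by the commutators in $S$ of lengths $2,\dots,2n$, together with finitely many words found by integer linear algebra. Multiply each of these generators by an element of $N^d$ to bring it into $\ker\kappa$. Add representatives of a basis of $\ker(1-\gamma_n)$. This gives a finite set generating $H_{d+1}$ modulo $N^{d+1}$.

Suppose also that $\lambda^*$ has been moved by $H$ so that $\lambda^*\equiv\lambda$ modulo $N^d$. Test whether the class of $\lambda^*\lambda^{-1}$ in the cokernel lies in the image of $\bar\kappa$. If it does not, the links are not marked link homotopic. If it does, an element of $H_d$ improves the congruence to one modulo $N^{d+1}$. Since $N^n=1$, this decides marked link homotopy. It also produces generators of the stabilizer $H_n$ of $\lambda$.

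It remains to find generators of the self-equivalences of $L$. Let $m$ be the meridian paired with $\lambda$. For $(u,\theta')\in H_n$, extend a link homotopy inducing $\theta'$ over the last component, and then apply 2.2. This gives a marked link homotopy from $L$ to itself whose equivalence $\theta$ induces $\theta'$ and satisfies $u\,\theta(m)\,u^{-1}=m$.

By 4.1 these two conditions determine $\theta$ up to an inner equivalence. So we have a homomorphism from $H_n$ to the marked self-equivalences of $L$ modulo inner ones. It is onto, because every marked self-equivalence can be changed by an inner one so that $\theta'\in Q$, and it then satisfies the two conditions for some $(u,\theta')\in H_n$. Link homotopies representing the images of the generators of $H_n$ are found by search. This completes the induction. $\square$
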